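\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Que}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\an}{\mathrm{an}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\RHom}{R\mathcal{H}om}
\title{Proper Direct Images on Rigid Spaces\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
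\begin{abstract}
Let $f$ be a proper morphism of rigid analytic spaces over a perfect field of characteristic $p$.
We show that the sheaves $R^qf_*\mathbb{F}_\ell$ are Zariski-constructible for $\ell\neq p$.
More generally, $R^qf_*$ preserves the sheaves which come locally from constructible sheaves on spectra of affinoid algebras.
To control their wild ramification, we show that a finite \'etale covering extends across an analytic subset
as soon as its restrictions to curves extend.
\end{abstract}

Constructibility of \'etale sheaves on schemes is preserved by proper direct images.
For rigid analytic spaces, Hansen introduced Zariski-constructible sheaves,
which are lisse on the strata of a stratification by analytic subsets,
and conjectured that in characteristic $0$ they are stable under the usual operations \cite{Ha}.
Bhatt-Hansen proved this conjecture, the main point being the case of a proper direct image \cite{BH}.
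Their proof uses resolution of singularities, generic smoothness,
and the fact that in characteristic $0$ every finite \'etale covering of a Zariski open subset of a normal space
extends to a ramified covering \cite{Lu}, \cite{Ha}.

In characteristic $p$, the first of these tools is unavailable and the other two are false.
A lisse sheaf on a punctured disc can have unbounded wild ramification at the origin (cf.\ \cite{Ra}),
and a Zariski-constructible sheaf on $\mathbb{P}^1$ can have infinite cohomology (Remark \ref{examples}).
So the theorem of Bhatt-Hansen does not carry over as stated, and the problem is the following.

\begin{Que}\label{question}
Let $f\colon X\to Y$ be a proper morphism of rigid spaces in characteristic $p\neq\ell$.
Are the sheaves $R^qf_*\mathbb{F}_\ell$ Zariski-constructible?
Is there a class of Zariski-constructible sheaves which contains the lisse sheaves and is stable under the usual operations?
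\end{Que}

The first part is known if $f$ is algebraic over $Y$ \cite[3.7]{Hu},
if $f$ is smooth (see \cite[IV.2]{FS}),
and if $Y$ is a point, by Berkovich's finiteness theorem \cite{Be3}.
To our knowledge the general case has been open.
We answer both parts affirmatively over every perfect ground field,
in particular over every algebraically closed one.

Let $K$ be a perfect complete non-archimedean field of characteristic $p>0$
and $\Lambda$ a finite field of characteristic $\ell\neq p$.
We call a sheaf of $\Lambda$-modules on a rigid space {\it meromorphic}
if, on the members $\Spa A$ of some affinoid open covering,
it comes from a constructible sheaf on $\Spec A$ (Definition \ref{def}).
Lisse sheaves are meromorphic.

\begin{Thm}\label{main}
Let $f\colon X\to Y$ be a proper morphism of rigid spaces over $K$
and $\cF$ a meromorphic sheaf on $X$.
Then $R^qf_*\cF$ is meromorphic for every $q$.
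In particular it is Zariski-constructible.
\end{Thm}

Stability under the other operations follows (Corollary \ref{six}).
Meromorphic sheaves can be recognized on curves,
provided that we allow curves over extensions of $K$:

\begin{Thm}\label{criterion}
For a sheaf $\cF$ of $\Lambda$-modules on a rigid space $X$ over $K$, the following conditions are equivalent.
\begin{enumerate}[{\rm (i)}]
\item $\cF$ is meromorphic.
\item $\cF$ is Zariski-constructible and its pullback to every curve in $X$ is meromorphic.
\item On every affinoid open $\Spa A\subset X$, the sheaf $\cF$ comes from a constructible sheaf on $\Spec A$.
\end{enumerate}
\end{Thm}

Over an imperfect field, these results apply after base change to the completed perfection.
We do not prove that the resulting strata descend to the original field.

Both theorems rest on an extension theorem for coverings (Theorem \ref{extension}).
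To prove it, we construct functions of moderate growth on the perfection of the covering,
by an approximation argument of the kind used for the perfectoid Abhyankar lemma \cite{An}.
We then project them back to the covering.
The norm of the projection is bounded by the ramification along one line, with generic base point and generic direction.
The use of such a generic arc to measure ramification over an imperfect residue field goes back to Borger \cite{Bo}.

The other ingredient of Theorem \ref{main} is local acyclicity over a dense open subset of the base,
which we obtain after a finite sequence of blow-ups and open coverings (Proposition \ref{generic}).
It combines Deligne's argument for schemes \cite{De},
in the form suggested by the duality criterion of Lu-Zheng \cite{LZ},
with overconvergent Weierstrass preparation as in \cite{Sc} and \cite{Ma}.

\paragraph{Notations and terminologies}
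The fields $K$ and $\Lambda$ are as above, and all sheaves are \'etale sheaves of $\Lambda$-modules.
The valuation of $K$ is non-trivial, so $|K^\times|$ is dense in $\mathbb{R}_{>0}$.
We fix $\varpi\in K$ with $0<|\varpi|<1$.

A {\it rigid space} is an adic space locally of finite type over a complete non-archimedean field.
When we speak of absolute values, arcs or Shilov boundaries, we use the associated Berkovich space.
Properness is in the sense of Kiehl \cite[9.6.2]{BGR}.
We write $\bB^d(R)$ for the closed polydisc of radius $R$, and $\bB^d=\bB^d(1)$.
The closed unit disc with coordinate $x$ is $\Delta$, and $\Delta^*=\Delta\setminus\{0\}$.

A {\it curve} is a smooth affinoid space $C$ of pure dimension one
over an algebraically closed complete extension $L$ of $K$.
A {\it curve in $X$} is a curve $C$ with an $L$-morphism $\gamma\colon C\to X_L$.

A sheaf is {\it lisse} if it is locally constant with finite stalks.


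\section{Preliminaries on algebraic sheaves}

Let $A$ be an affinoid algebra and $U$ a scheme of finite type over $A$.
We denote the analytification of $U$ by $U^\an$ and the pullback of a sheaf $\cG$ to $U^\an$ by $\cG^\an$.
This functor is exact and commutes with $R\pi_*$ for proper $\pi$ \cite[3.7.2]{Hu}.

\begin{Def}\label{def}
A sheaf on $\Spa A$ is {\it algebraic} if it is isomorphic to $\cG^\an$ for a constructible sheaf $\cG$ on $\Spec A$.
A sheaf on a rigid space $X$ is {\it meromorphic} if it is algebraic on the members of an affinoid open covering.
It is {\it Zariski-constructible} if it is lisse on the strata of a locally finite stratification of $X$ by Zariski locally closed subsets.
\end{Def}

Meromorphic sheaves are stable under tensor products and pullbacks, including extension of the ground field.

We will use the Riemann extension theorem \cite{Ba}:
on a normal rigid space, a bounded function on the complement of a nowhere dense closed analytic subset extends uniquely.
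In particular, removing such a subset does not change the set of connected components.
By normalization, compactification and GAGA, it follows that $\pi_0(U^\an)=\pi_0(U)$ for $U$ as above.

\begin{Thm}[Gabber {\cite[XIII]{ILO}}, Berkovich {\cite[\S\S1--2]{Be3}}]\label{finiteness}
Let $A$ be an affinoid algebra over a complete non-archimedean field $L$ of characteristic $p$,
let $j\colon U\to\Spec A$ be an open immersion, and let $\cG$ be a constructible sheaf on $U$.
\begin{enumerate}[{\rm (i)}]
\item $Rj_*\cG$ is bounded and constructible, and $(Rj_*\cG)^\an\simeq Rj^\an_*\cG^\an$.
\item If $L$ is algebraically closed, the groups $H^q(U^\an,\cG^\an)$ are finite.
\end{enumerate}
\end{Thm}

Part (ii) is the combination of (i) with the finiteness of the cohomology of an algebraic sheaf on $\Spa A$.

\begin{Lem}\label{faithful}
\begin{enumerate}[{\rm (i)}]
\item The functor $\cG\mapsto\cG^\an$ is fully faithful on constructible sheaves on $\Spec A$.
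\item A meromorphic sheaf is lisse outside a nowhere dense closed analytic subset.
It is Zariski-constructible.
\end{enumerate}
\end{Lem}
\begin{proof}
(i) By adjunction, it is enough to see that $H^0(U,\cG)=H^0(U^\an,\cG^\an)$ for $U$ affine and \'etale over $A$.
Both sides are left exact in $\cG$,
and a constructible sheaf embeds in a finite sum of sheaves $g_*M$ with $g$ finite and $M$ constant.
For $\cG=g_*M$ the equality follows from the comparison of $\pi_0$.

(ii) For $\cG$ constructible on $\Spec A$, let $N(\cG)$ be the complement of the largest open subset on which $\cG$ is lisse.
It is nowhere dense.
A point lies outside $N(\cG)$ if and only if all specialization maps from the stalk at this point are bijective.
If $\Spa A'\subset\Spa A$ is an affinoid open, then $A\to A'$ is flat,
so the induced maps of strict localizations are surjective.
Hence $N(\cG|_{\Spec A'})$ is the inverse image of $N(\cG)$.
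By (i), the sets $N(\cG)^\an$ attached to a meromorphic sheaf therefore glue.
This proves the first statement, and the second follows by induction on the dimension.
\end{proof}

The next lemma follows the argument used in \cite{Ha} in characteristic $0$.

\begin{Lem}\label{algebraic}
A sheaf $\cF$ on an affinoid space $X$ is algebraic if and only if it has the following property.
\begin{itemize}
\item[$(*)$] There are a finite partition of $X$ into Zariski locally closed subsets $Z_i$
and finite morphisms $g_i\colon Y_i\to X$ with $Y_i$ normal,
such that $Y_i^\circ=g_i^{-1}(Z_i)$ is a dense Zariski open subset of $Y_i$,
it maps onto $Z_i$, and $\cF|_{Y_i^\circ}$ is constant with finite stalk $M_i$.
\end{itemize}
\end{Lem}
\begin{proof}
Suppose $\cF=\cG^\an$.
Any given partition can be refined to one whose members are normal and connected and on which $\cG$ is lisse.
Normalizing their closures in finite \'etale coverings which trivialize $\cG$, we get $(*)$.

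Conversely, assume $(*)$, and let $j_i\colon Y_i^\circ\to Y_i$ be the inclusion.
As $Y_i$ is normal, $j_{i*}M_i=M_i$.
The maps $g_i^*\cF\to j_{i*}j_i^*g_i^*\cF=M_i$ give an injection of $\cF$ into the algebraic sheaf $\cG=\bigoplus_ig_{i*}M_i$.
Choose data as in $(*)$ for $\cG$, with a partition on which $\cF$ is also lisse.
A lisse quotient of a constant sheaf is constant on each connected component,
so $\cG/\cF$ satisfies $(*)$ and embeds in an algebraic sheaf $\cG'$.
Then $\cF=\ker(\cG\to\cG')$ is algebraic by Lemma \ref{faithful} (i).
\end{proof}

\begin{Lem}\label{tensor}
Let $C^\circ$ be the complement of finitely many classical points in a curve $C$,
and $\cL$ a lisse sheaf of rank $n$ on $C^\circ$.
\begin{enumerate}[{\rm (i)}]
\item $H^q(C^\circ,\cL)=0$ for $q\geq2$.
\item If $H^1(C^\circ,\cL^{\otimes m})$ is finite for every $m\geq0$,
then $H^1(V,\Lambda)$ is finite for the covering $V=\Isom(\Lambda^n,\cL)$ of $C^\circ$.
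\end{enumerate}
\end{Lem}
\begin{proof}
The space $C^\circ$ is an increasing union of affinoid curves.
On each of them the cohomology of $\cL$ is finite and vanishes in degrees $\geq2$ \cite[\S6]{Be2}.
This gives (i).

For (ii), we may assume $C$ is connected. Let $G$ be the monodromy group of $\cL$.
The matrix coefficients of $\cL$ separate the points of $G$, so they generate the algebra of all functions $G\to\Lambda$.
Thus the regular representation of $G$ is a quotient of a finite sum of sheaves $\cL^{\otimes m}$.
By (i), its $H^1$ is finite.
The direct image of $\Lambda_V$ is a sum of copies of the regular representation.
\end{proof}


\section{Extension of coverings}
\subsection{Statement of the extension theorem}

\begin{Thm}\label{extension}
Let $Y$ be a normal affinoid space over $K$, let $D\subset Y$ be a nowhere dense closed analytic subset,
and let $V\to Y\setminus D$ be a finite \'etale covering.
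For a curve $\gamma\colon C\to Y_L$ such that $\gamma^{-1}(D)$ is finite,
denote by $V_\gamma\to C\setminus\gamma^{-1}(D)$ the pullback of $V$.
The following conditions are equivalent.
\begin{enumerate}[{\rm (i)}]
\item $V$ is the restriction of a finite morphism $\overline{V}\to Y$, with $\overline V$ normal and $V$ dense in $\overline V$.
\item For every such $\gamma$, the covering $V_\gamma$ is the restriction of a finite morphism to $C$.
\item For every such $\gamma$, the group $H^1(V_\gamma,\Lambda)$ is finite.
\end{enumerate}
\end{Thm}

The implication (i)$\Rightarrow$(ii) is obtained by base change,
and (ii)$\Rightarrow$(iii) is a case of Theorem \ref{finiteness} (ii).
The rest of this section proves (iii)$\Rightarrow$(i).

\subsection{Curve case}
If $b$ is a function on a space \'etale over a polydisc with coordinates $u$,
we write $\sum_\beta(\partial^{[\beta]}b)h^\beta$ for its Taylor expansion under $u\mapsto u+h$.
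The operators $\partial^{[\beta]}$ are the Hasse derivatives.

Let $L$ be an algebraically closed complete extension of $K$ and $V\to\Delta_L^*$ a finite \'etale covering.
For $0<\rho\leq1$, let $\eta_\rho$ be the Gauss point of radius $\rho$,
and let $|c|_\rho$ be the maximum of $|c|$ over the points of $V$ above $\eta_\rho$.

\begin{Lem}\label{curve}
Assume that $H^1(V,\Lambda)$ is finite.
Then there are $\rho_0>0$ and $N\geq0$ such that
$$|\partial^{[k]}c|_\rho\leq\rho^{-Nk}|c|_\rho$$
for all $\rho<\rho_0$, all $k\geq0$,
and all functions $c$ on the inverse image of an open annulus containing $\eta_\rho$.
\end{Lem}
\begin{proof}
We use the structure theory of analytic curves \cite[Chapter 4]{Be1}.
We first show that, over $|x|\leq r_0$ for some $r_0>0$,
the space $V$ contains no point of positive genus and no embedded circle.

Let $y$ be a point of positive genus with $|x(y)|<1$.
A neighborhood of $y$ embeds in a projective curve with good reduction,
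in such a way that $y$ corresponds to the generic point of the special fiber.
A non-trivial $\mathbb{Z}/\ell$-torsor on the special fiber lifts to a torsor
which is non-trivial at $y$ and trivial on the complement of $y$.
Gluing it with the trivial torsor on $V\setminus\{y\}$, we obtain a class in $H^1(V,\Lambda)$.
These classes are linearly independent, so there are finitely many such $y$.
If there were circles arbitrarily close to $x=0$,
there would be an infinite locally finite family of disjoint circles.
The topological space $|V|$ has dimension one, so $H^1(|V|,\Lambda)$ surjects onto the $H^1$ of their union.
This is impossible, because $H^1(|V|,\Lambda)$ injects into $H^1(V,\Lambda)$.

Let $\Gamma\subset V$ be the inverse image of the ray $\{\eta_\rho\mid0<\rho\leq r_0\}$.
By simultaneous semistable reduction (see \cite{ABBR}),
it is a locally finite graph whose projection to the ray is open and is injective on each edge.
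So every point of $\Gamma$ lies on a continuous section over $(0,r_0]$.
As there are no circles, the set where two sections agree is an interval.
Hence two sections either coincide near $0$ or are disjoint near $0$,
and a section is determined by its germ at $0$ and its value at $r_0$.
Since the fibers of $\Gamma$ have bounded cardinality, there are only finitely many sections.
After decreasing $r_0$, the graph $\Gamma$ is a disjoint union of sections $\sigma_1,\dots,\sigma_m$.
If two of them lie in the same connected component of the part of $V$ over $|x|\leq r_0$,
then all paths between them contain one and the same compact arc.
Decreasing $r_0$ again, we may assume that they lie in distinct components.

Fix $\sigma=\sigma_i$ and $r<r'\leq r_0$ in $|L^\times|$.
Let $W$ be the component of the inverse image of $\{r\leq|x|\leq r'\}$ which contains $\sigma([r,r'])$.
Its Shilov boundary is $\{\sigma(r),\sigma(r')\}$.
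By \cite{vdP}, it is the complement of finitely many open discs in a smooth projective curve.
This curve has genus $0$, since $W$ has no circles and no points of positive genus.
The boundary point of each removed disc is $\sigma(r)$ or $\sigma(r')$.
Therefore $W$ contains the open annulus in $\mathbb{P}^1$ between these two points, whose skeleton is $\sigma((r,r'))$.
Let $w$ be a coordinate of this annulus and put
$$\theta=\frac wx\,\frac{dx}{dw},\qquad\delta(\rho)=|\theta(\sigma(\rho))|.$$
Both $x$ and $\theta$ are units on the annulus, so $\log\delta$ is an affine function of $\log\rho$ on $(r,r')$.
The number $\delta(\rho)^{-1}$ is the norm of the operator $x\,d/dx$ on the completed residue field of $\sigma(\rho)$,
so it does not depend on $r$, $r'$ or $w$.
Consequently $\log\delta$ is affine in $\log\rho$ on the whole of $(0,r_0)$.

Now take absolute values at $\sigma(\rho)$.
For a Laurent series $g(w)$, the coefficients of $g(w(1+z))$ as a series in $z$ have absolute value at most $|g|$.
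Hence the equation $x(w(1+z))=x+h$ has the form
$$h/x=\theta z+\sum_{k\geq2}\theta_kz^k,\qquad|\theta|\leq1,\quad|\theta_k|\leq1.$$
Dividing by $\theta^2$ and inverting the series,
we see that $z/\theta$ is a power series in $h/(x\theta^2)$ with coefficients of absolute value at most $1$.
Substitution in $c(w(1+z))$ gives $|\partial^{[k]}c|\leq(\rho\,\delta(\rho)^2)^{-k}|c|$.
For $N$ large and $\rho$ small we have $\rho\,\delta(\rho)^2\geq\rho^N$ for each of the sections $\sigma_i$.
\end{proof}

\subsection{The generic line}\label{line}
Let $d\geq1$ and let $V\to\bB^{d-1}\times\Delta^*$ be a finite \'etale covering over $K$.
We write $u=(s_1,\dots,s_{d-1},x)$ for the coordinates and put $A=K\langle u\rangle$.
For $r\in|K^\times|$ with $r\leq1$, let $A_r$ be the ring of functions on $\{r\leq|x|\leq1\}$,
and $E_r$ the finite \'etale $A_r$-algebra of functions on its inverse image in $V$.
We now denote by $\eta_\rho$ the Gauss point of polyradius $(1,\dots,1,\rho)$,
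and define $|\cdot|_\rho$ on $E_r$ as before for $r\leq\rho\leq1$.
The supremum norm of $E_r$ is $\max(|\cdot|_r,|\cdot|_1)$.
These seminorms extend to the perfection $E_r^\perf$.

Since $K$ is perfect and $E_r$ is \'etale over $A_r$, we have
$$A_r^\perf=\bigoplus_\alpha u^\alpha A_r,\qquad
E_r^\perf=E_r\otimes_{A_r}A_r^\perf=\bigoplus_\alpha u^\alpha E_r,$$
where $\alpha$ runs through $(\mathbb{Z}[1/p]\cap[0,1))^d$.
We write $b=\sum u^\alpha b_\alpha$ for this decomposition.
The trace $\Tr\colon E_r^\perf\to A_r^\perf$ does not increase $|\cdot|_\rho$.
If $\sum e_i\otimes e_i^*\in E_r\otimes_{A_r}E_r$ is the idempotent of the diagonal, then
\begin{equation}\label{dual}
b=\sum_ie_i\Tr(e_i^*b)\qquad\text{for all }b\in E_{r'}^\perf,\ r\leq r'\leq1.
\end{equation}

Let $a$ and $a'$ be two $(d-1)$-tuples of variables,
and $L$ a completed algebraic closure of $K(a,a')$ with its Gauss norm.
The {\it generic line} is the curve
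$$\gamma\colon\Delta_L\to(\bB^{d-1}\times\Delta)_L,\qquad x\mapsto(a+a'x,\,x).$$

\begin{Lem}\label{projection}
Assume that $H^1(V_\gamma,\Lambda)$ is finite for the generic line $\gamma$.
Then there is an integer $M\geq1$ such that
$$|b_\alpha|_\rho\leq M\rho^{-M}|b|_\rho$$
for all $r<\rho\leq1$, all $b\in E_r^\perf$ and all $\alpha$.
\end{Lem}
\begin{proof}
Let $\rho_0<1$ and $N$ be given by Lemma \ref{curve} for $V_\gamma$.
We may assume $\rho_0\in|K^\times|$.
Suppose first that $\rho\geq\rho_0$.
By \eqref{dual} for $E_{\rho_0}$, we have $b_\alpha=\sum e_i\Tr(e_i^*b)_\alpha$.
Since $|g_\alpha|_\rho\leq\rho^{-1}|g|_\rho$ for $g\in A_r^\perf$,
the ratio $|b_\alpha|_\rho/|b|_\rho$ is bounded by a constant.

Suppose $\rho<\rho_0$. For $c\in E_r$, the chain rule gives
$$\partial^{[k]}(\gamma^*c)=\sum_{|\beta|=k}(a'_1)^{\beta_1}\cdots(a'_{d-1})^{\beta_{d-1}}\,\gamma^*(\partial^{[\beta]}c).$$
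The substitution $s=a+a'x$ preserves the Gauss norm for which $x$ has radius $\rho$ and the other variables have radius $1$.
So $\gamma$ sends the Gauss point of radius $\rho$ to $\eta_\rho$,
and the residue classes of the $a'_i$ are algebraically independent
over the reduction of the completed residue field of $\eta_\rho$.
They remain so over the reduction of any finite extension of this field.
The monomials in $a'$ in the sum are distinct,
so the absolute value of the sum is the maximum of the absolute values of its terms.
Lemma \ref{curve} now gives
\begin{equation}\label{hasse}
|\partial^{[\beta]}c|_\rho\leq\rho^{-N|\beta|}|c|_\rho\qquad\text{for all }\beta.
\end{equation}

Choose a power $q$ of $p$ such that $c=b^q$ lies in $E_r$.
Then $c=\sum_\nu u^\nu b_{\nu/q}^q$, where $\nu\in\{0,\dots,q-1\}^d$, and the other $b_\alpha$ vanish.
For $\beta$ in the same range,
$$\partial^{[\beta]}c=\sum_{\nu\geq\beta}\binom\nu\beta u^{\nu-\beta}b_{\nu/q}^q.$$
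This linear system is unitriangular with coefficients in $\mathbb{F}_p[u]$.
Solving it and using \eqref{hasse}, we get $|b_{\nu/q}|_\rho^q\leq\rho^{-Ndq}|b|_\rho^q$.
Thus $|b_\alpha|_\rho\leq\rho^{-Nd}|b|_\rho$.
\end{proof}

\subsection{Existence of bounded functions}
We keep the notation of \ref{line} and the assumption of Lemma \ref{projection}.
Let $B$ be the ring of bounded functions on $V$.

\begin{Lem}\label{bounded}
For every non-zero $c\in E_1$, there exists $b\in B$ such that $\Tr(cb)\neq0$ in $A_1$.
\end{Lem}
\begin{proof}
The idempotent of the diagonal is its own $q$-th root in the reduced ring $E_r^\perf\otimes_{A_r^\perf}E_r^\perf$.
So \eqref{dual} remains true when the $e_i$ and $e_i^*$ are replaced by their $q$-th roots.
Therefore, for any $r$ and any $\lambda>1$, the formula \eqref{dual} holds
with elements $e_i,e_i^*\in E_r^\perf$ of supremum norm at most $\lambda$.

Put $r_n=|\varpi|^{4^n}$ and $N_n=2-2^{1-n}$.
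Choose $n_0\geq0$ with $4|\varpi|^{2^{n_0}}<1/2$, and numbers $\lambda_n>1$ with $\prod_{n\geq n_0}\lambda_n^2\leq2$.
Put $C_{n_0}=2$ and $C_{n+1}=\lambda_n^2C_n$, so that $C_n\leq4$.
We construct $b_n\in E_{r_n}^\perf$ for $n\geq n_0$ such that, for $r_n\leq\rho\leq1$,
\begin{equation}\label{approx}
|b_n|_\rho\leq C_n\rho^{-N_n},\qquad|b_{n+1}-b_n|_\rho\leq4|\varpi|^{2^n}\rho^{-2}.
\end{equation}

Apply \eqref{dual} to $c$, with $r=r_{n_0}$ and $\lambda=2$.
One of the $e_i^*$ satisfies $|\Tr(ce_i^*)|_1\geq|c|_1/2$, and we take it as $b_{n_0}$.
Given $b_n$, apply \eqref{dual} with $r=r_{n+1}$ and $\lambda=\lambda_n$.
We obtain $b_n=\sum e_ig_i$, where $g_i\in A_{r_n}^\perf$ and $|g_i|_\rho\leq\lambda_nC_n\rho^{-N_n}$.
Expand $g_i$ in rational powers of $x$, and let $g_i'$ be the sum of the terms of exponent at least $-N_{n+1}$.
Then $g_i'$ is defined for all $x\neq0$, and
\begin{align*}
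|g_i'|_\rho&\leq|g_i|_1\,\rho^{-N_{n+1}}\leq\lambda_nC_n\rho^{-N_{n+1}}&&(0<\rho\leq1),\\
|g_i-g_i'|_\rho&\leq|g_i|_{r_n}(\rho/r_n)^{-N_{n+1}}\leq\lambda_nC_nr_n^{N_{n+1}-N_n}\rho^{-N_{n+1}}&&(r_n\leq\rho\leq1).
\end{align*}
Since $r_n^{N_{n+1}-N_n}=|\varpi|^{2^n}$, the element $b_{n+1}=\sum e_ig_i'$ satisfies \eqref{approx}.

For $g\in A_1^\perf$ we have $|g|_1=\max_\alpha|g_\alpha|_1$.
Also $\Tr(cb_n)_\alpha=\Tr(cb_{n,\alpha})$.
So we can fix $\alpha$ with $|\Tr(cb_{n_0,\alpha})|_1\geq|c|_1/2$, and for this $\alpha$,
$$|\Tr(c(b_{n+1,\alpha}-b_{n,\alpha}))|_1\leq|c|_1\,|b_{n+1}-b_n|_1\leq4|\varpi|^{2^{n_0}}|c|_1<|c|_1/2.$$
By \eqref{approx} and Lemma \ref{projection}, the sequence $(b_{n,\alpha})_n$ converges in every $E_r$.
Its limit is a function $b'$ on $V$ with $\Tr(cb')\neq0$ and $|b'|_\rho\leq4M\rho^{-M-2}$ for all $\rho$.
The function $b=x^{M+2}b'$ is bounded and has the required property.
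\end{proof}

\begin{Prop}\label{product}
The ring $B$ is a finite normal $A$-algebra without $A$-torsion, and $V=\Spa B\setminus\{x=0\}$.
\end{Prop}
\begin{proof}
Let $n$ be the degree of $V$.
By Lemma \ref{bounded} and the non-degeneracy of the trace form, $B$ spans $E_1\otimes_{A_1}\Frac A_1$.
So there are $b_1,\dots,b_n\in B$ with $\delta=\det(\Tr(b_ib_j))\neq0$.
A bounded function on $\bB^{d-1}\times\Delta^*$ lies in $A$, so $\Tr(B)\subset A$.
By Cramer's rule, $\delta B\subset\bigoplus Ab_i$.
Hence $B$ is finite and torsion-free of rank $n$ over $A$.
An element of $B\otimes_A\Frac A$ which is integral over $A$ lies in each of the normal rings $E_r$ and is bounded.
Thus $B$ is normal, and so is $B\otimes_AA_r$.
The map $B\otimes_AA_r\to E_r$ of finite torsion-free $A_r$-algebras is an isomorphism over $\Frac A_r$.
By normality it is an isomorphism.
\end{proof}

\subsection{General case}
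\begin{proof}[Proof of Theorem \ref{extension}]
Assume (iii). We may assume $Y$ is connected of dimension $d\geq1$.

Take a Noether normalization $(t_1,\dots,t_d)\colon Y\to\bB^d$.
As $K$ is perfect, $Y$ is generically smooth.
Choose power-bounded $y_1,\dots,y_d\in\cO(Y)$ whose differentials are generically a basis.
Finiteness of a morphism of affinoids is detected on the reductions \cite[6.3.5]{BGR}.
Hence $(t_i^p+\varpi y_i)_i$ defines a finite and generically \'etale morphism $Y\to\bB^d$.
After an automorphism of $\bB^d$, with coordinates $(s,t)$,
its branch locus and the image of $D$ lie in the zero set of a Weierstrass polynomial $W\in K\langle s\rangle[t]$ of positive degree.
We now use a variant of Abhyankar's trick (cf.\ \cite{Ke}).
The morphism
$$\bB^d\to\bB^{d-1}\times\Delta,\qquad(s,t)\mapsto(s,\,W^p(1+\varpi t))$$
is finite, and it is \'etale outside $W=0$ because $\partial x/\partial t=\varpi W^p$.
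The composite $\nu\colon Y\to\bB^{d-1}\times\Delta$ is finite and is \'etale over $x\neq0$,
and $D'=\nu^{-1}(\{x=0\})$ contains $D$.

Regard $V'=V|_{Y\setminus D'}$ as a covering of $\bB^{d-1}\times\Delta^*$.
Let $\gamma$ be the generic line,
and $C$ the normalization of the one-dimensional part of the pullback of $Y$ by $\gamma$.
Then $C$ is a curve in $Y$,
and $V'_\gamma$ is obtained from the pullback of $V$ to $C$ by removing finitely many points.
By (iii) and purity on smooth curves, $H^1(V'_\gamma,\Lambda)$ is finite.
Proposition \ref{product} therefore applies to $V'$.
Functions on $Y$ are bounded on $V'$, so the normal space $\overline V=\Spa B$ is finite over $Y$.
Over $Y\setminus D$, the two finite normal coverings $\overline V$ and $V$ agree outside $D'$.
They agree everywhere by the Riemann extension theorem.
\end{proof}

\begin{Rem}\label{examples}
Assume $K$ is algebraically closed.
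Let $g=\sum_{p\nmid i}a_it^i$ be an entire function which is not a polynomial,
and let $\pi\colon V\to\mathbb{A}^1$ be the covering $z^p-z=g$.
If it extended across $\infty$, then by GAGA $g$ would differ from a polynomial by $h^p-h$ for an entire function $h=\sum h_jt^j$.
For large $i$ prime to $p$ this forces $h_{ip^k}=-a_i^{p^k}$ for all $k$, which is impossible if $a_i\neq0$.
By Theorem \ref{extension} and its proof for $d=1$, the group $H^1(V,\Lambda)$ is infinite.
By Poincar\'e duality, so is $H^1_c(V,\Lambda)$.
Thus the extension by zero of $\pi_*\Lambda$ to $\mathbb{P}^1$ is a Zariski-constructible sheaf with infinite $H^1$,
and Theorem \ref{main} cannot be extended to all Zariski-constructible sheaves.
\end{Rem}


\section{Meromorphic sheaves and curves}

\begin{proof}[Proof of Theorem \ref{criterion}]
The implication (iii)$\Rightarrow$(i) is trivial, and (i)$\Rightarrow$(ii) follows from Lemma \ref{faithful} (ii).
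Assume (ii), with $X$ affinoid.
Take a finite partition of $X$ into normal connected Zariski locally closed subsets on which $\cF$ is lisse.
Let $Z$ be one of them, $Y$ the normalization of its closure,
and $V=\Isom(\Lambda^n,\cF|_Z)$, where $n$ is the rank of $\cF|_Z$.
Let $\gamma\colon C\to Y_L$ be a curve such that $\gamma^{-1}(Y\setminus Z)$ is finite.
The sheaf $\gamma^*\cF$ is algebraic on the members of a finite affinoid covering of $C$.
Over each of them, and over their intersections, $V_\gamma$ is a Zariski open subset of an affinoid.
Hence $H^1(V_\gamma,\Lambda)$ is finite by Theorem \ref{finiteness} (ii).
By Theorem \ref{extension}, $V$ extends to a finite normal covering of $Y$.
So $\cF$ satisfies $(*)$ and is algebraic.
\end{proof}

\begin{Cor}\label{serre}
Meromorphic sheaves are stable under kernels, cokernels and extensions.
\end{Cor}
\begin{proof}
We may work on an affinoid.
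Kernels and cokernels are handled by Lemma \ref{faithful} (i).
Let $\cF$ be an extension of two algebraic sheaves, and choose data as in $(*)$ which serve for both.
On $Y_i^\circ$, the sheaf $\cF$ is an extension of constant sheaves,
so it is trivialized by a torsor $V$ under a finite $\ell$-group.
On a curve, the direct image of $\Lambda_{V_\gamma}$ is an iterated extension of constant sheaves.
Hence $H^1(V_\gamma,\Lambda)$ is finite.
By Theorem \ref{extension}, $V$ extends over $Y_i$, and $\cF$ satisfies $(*)$.
\end{proof}


\section{Generic local acyclicity}
\subsection{A criterion for local acyclicity}
We use universal local acyclicity, abbreviated to ULA, in the sense of \cite[IV.2]{FS}.
For separated morphisms of rigid spaces $X\to T$, it has the following properties.
\begin{enumerate}[(U1)]
\item It is \'etale local on $X$, and is stable under base change, cones and direct summands.
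A lisse sheaf on a smooth $T$-space is ULA.
\item It is preserved by direct images under proper $T$-morphisms.
A complex on $T$ which is ULA over $T$ has lisse cohomology sheaves \cite[IV.2.9, IV.2.11]{FS}.
\item For complexes $\cF$ on $X$ and $\cG$ on $X'$, let $\Phi(\cF,\cG)$ be the cone of the natural map
$$p_1^*\mathbb{D}_{X/T}\cF\otimes p_2^*\cG\longrightarrow\RHom(p_1^*\cF,Rp_2^!\cG)$$
on $X\times_TX'$.
If $\cF$ is ULA, then $\Phi(\cF,\cG)=0$ for all $\cG$.
Conversely, if $\Phi(\cF,\cF)=0$, then $\cF$ is ULA \cite[IV.2.15, IV.2.19, IV.2.23]{FS}.
\end{enumerate}

\begin{Lem}\label{isolated}
Let $\pi\colon P\to Z$ be a proper morphism of separated rigid spaces over $T$.
Let $S\subset P$ be a closed analytic subspace which is finite over $Z$, and $E\subset P$ an open subset containing $S$.
Let $\cG$ be a sheaf on $P$.
If $\cG|_{E\setminus S}$ and $R\pi_*\cG$ are ULA over $T$, then so is $\cG|_E$.
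\end{Lem}
\begin{proof}
Put $\Phi=\Phi(\cG,\cG|_E)$, a complex on $P\times_TE$.
By (U3), it vanishes on $(E\setminus S)\times_TE$.
As $P$ is the union of the open subsets $E$ and $P\setminus S$,
the restriction $\Phi_S$ of $\Phi$ to $S\times_TE$ is a direct summand of $\Phi$.
Proper base change, the projection formula and duality give
$$R(\pi\times\mathrm{id})_*\Phi\simeq\Phi(R\pi_*\cG,\cG|_E)=0.$$
The morphism $S\times_TE\to Z\times_TE$ is finite, so $\Phi_S=0$.
Hence $\Phi$ vanishes on $E\times_TE$, and we conclude by (U3).
\end{proof}

\subsection{Local acyclicity after blow-ups}
\begin{Def}
Let $Y$ be a reduced affinoid space.
An {\it elementary covering} of $Y$ is a finite affinoid open covering of the blow-up of $Y$
along a nowhere dense, possibly empty, closed subspace.
A {\it blow-up covering} $\{Y_i\to Y\}$ is a family obtained from $\{Y\}$
by replacing a member with an elementary covering of it, finitely many times.
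\end{Def}

Each $Y_i$ is a reduced affinoid of dimension at most $\dim Y$.
The inverse image in $Y_i$ of a dense Zariski open subset of $Y$ is dense.

\begin{Prop}\label{generic}
Let $Y$ be a reduced affinoid space over $K$, let $R>1$ be in $|K^\times|$,
and let $\cF$ be an algebraic sheaf on $Y\times\bB^d(R)$.
Then there are a blow-up covering $\{Y_i\to Y\}$ and dense Zariski open subsets $U_i\subset Y_i$
such that the pullback of $\cF$ to $U_i\times\bB^d$ is ULA over $U_i$.
\end{Prop}
\begin{proof}
We use induction on $d$.
For $d=0$, the sheaf $\cF$ is lisse on a dense Zariski open subset.
Let $d\geq1$.
We are free to replace $Y=\Spa A$ by the members of a blow-up covering.
We also write $\cF$ for the constructible sheaf from which $\cF$ comes.

{\it Step 1: Weierstrass preparation.}
Choose a non-zero-divisor $F=\sum a_Iu^I$ in $\cO(Y\times\bB^d(R))$ such that $\cF$ is lisse where $F\neq0$.
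The ideal generated by the $a_I$ lies in no minimal prime of $A$.
After blowing it up, we may assume that it is generated by a non-zero-divisor $a$.
By the open mapping theorem, $F=aF'$ with $F'=\sum a'_Iu^I\in\cO(Y\times\bB^d(R))$,
and the $a'_I$ generate the unit ideal.

Let $y$ be a Berkovich point of $Y$, and $J$ the finite set of indices $I$ for which $|a'_I(y)|$ is maximal.
Choose positive integers $w_1,\dots,w_d$ with $w_d=1$ such that the weights $w\cdot I$, for $I\in J$, are distinct.
Let $I_0\in J$ have the largest weight, and call this weight $m$.
Take $\rho>1$ in $|K^\times|$ close enough to $1$.
Then $\rho^{w_k}\leq R$ for all $k$, and $|a'_I(y)|\rho^{w\cdot I}<|a'_{I_0}(y)|\rho^m$ for all $I\neq I_0$.
Since the series $F'$ converges, there are $\kappa<1$ and a rational neighborhood of $y$ on which $a'_{I_0}$ is invertible and
$$|a'_I/a'_{I_0}|\,\rho^{w\cdot I}\leq\kappa\rho^m\qquad(I\neq I_0).$$
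Finitely many such neighborhoods cover $Y$, so we may assume that this holds on $Y$.

Put $Z'=Y\times\prod_{k<d}\bB^1(\rho^{w_k})$ and $Z=Z'\times\bB^1(\rho)$.
The substitution $u_k\mapsto u_k+u_d^{w_k}$, for $k<d$, is an automorphism of $Z$ over $Y$ which preserves $Y\times\bB^d$.
It turns $u^{I_0}$ into a monic polynomial in $u_d$ of degree $m$ and norm $\rho^m$.
After this substitution, Weierstrass preparation shows that $F'$ is a unit times a monic polynomial $W\in\cO(Z')[u_d]$.
Weierstrass division gives $\cO(Z)/W^n=\cO(Z')[u_d]/W^n$ for all $n$.

{\it Step 2: algebraization in the last variable.}
Put $A'=\cO(Z')[1/a]$ and $S=\Spec A'[u_d]/(W)$.
The scheme $S$ is finite over $A'$ and is closed in $\Spec\cO(Z)[1/a]$.
The restriction $\cL$ of $\cF$ to its complement is lisse.

The noetherian rings $A'[u_d]$ and $\cO(Z)[1/a]$ have the same $W$-adic completion.
By Elkik's theorem (\cite[Th\'eor\`eme 5]{El}, see also \cite[5.4]{GR}),
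for a noetherian ring which is henselian along $W$,
completion does not change the category of finite \'etale coverings of the locus $W\neq0$.
Applying this to the henselizations of the two rings and passing to a finite level, we obtain
\begin{itemize}
\item an affine \'etale neighborhood $E$ of $S$ in $\Spec A'[u_d]$ and a lisse sheaf $\cL'$ on $E\setminus S$,
\item an \'etale neighborhood $N$ of $S$ in $\Spec\cO(Z)[1/a]$ and a morphism $N\to E$ over $\Spec A'[u_d]$,
\end{itemize}
such that $\cL$ and $\cL'$ become isomorphic on $N\setminus S$.
The morphism $N^\an\to E^\an$ is \'etale, since both spaces are \'etale over the analytic affine line over $Z'$.
Choose an open immersion of $E$ into a projective scheme $\pi\colon P\to\Spec A'$,
and let $\cG$ be the extension by zero of $\cL'$ to $P$.
The subscheme $S$ is closed in $P$ because it is finite over $A'$.

{\it Step 3: induction.}
Consider the constructible sheaf
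$$(\pi|_S)_*(\cF|_S)\oplus\bigoplus_qR^q\pi_*\cG$$
on $\Spec A'$.
Extend it by zero to $\Spec\cO(Z')$, analytify it, and restrict it to $Y\times\bB^{d-1}(\rho)$.
The induction hypothesis gives a blow-up covering $\{Y_i\}$ and dense Zariski open subsets $U_i$.
We may assume that $a$ is invertible on $U_i$.

Now pull everything back to $U_i\times\bB^{d-1}$.
There, $R\pi_*\cG$ and $(\pi|_S)_*(\cF|_S)$ are ULA over $U_i$.
The sheaf $\cG$ is lisse on the smooth space $(E\setminus S)^\an$.
By Lemma \ref{isolated}, it is ULA on $E^\an$, and hence on $N^\an$.
So the extension by zero of $\cL$ is ULA along $S^\an$.
Away from $S^\an$ it is lisse on a smooth space, and is ULA as well.
Lemma \ref{isolated} with $P=E=S^\an$ shows that $\cF|_S$ is ULA.
By (U1) and (U2), $\cF$ is ULA on $U_i\times\bB^{d-1}\times\bB^1(\rho)$, which contains $U_i\times\bB^d$.
\end{proof}

\begin{Cor}\label{generically lisse}
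Let $f\colon X\to Y$ be a proper morphism to a reduced affinoid space over $K$, and $\cF$ a meromorphic sheaf on $X$.
There is a blow-up covering $\{Y_i\to Y\}$ such that all the sheaves $R^qf_*\cF$
are lisse on a dense Zariski open subset of each $Y_i$.
\end{Cor}
\begin{proof}
We use proper base change \cite[4.4.1]{Hu}.
By the definition of properness, after passing to a finite affinoid covering of $Y$,
there are finitely many affinoid opens $X_j\subset X$ and closed immersions $X_j\to Y\times\bB^{d_j}(R)$ with $R>1$,
such that the inverse images of the $Y\times\bB^{d_j}$ cover $X$.
By Theorem \ref{criterion}, $\cF|_{X_j}$ is algebraic.
Apply Proposition \ref{generic} to the direct image of $\cF|_{X_j}$, for one $j$ after another.
We obtain a blow-up covering and dense Zariski open subsets $U_i$
such that $\cF$ is ULA on $X\times_YU_i$ over $U_i$.
The corollary follows from (U2).
\end{proof}


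\section{Proper direct images}

We first bound the ramification of a direct image.

\begin{Lem}\label{monodromy}
Let $f\colon X\to Y$ be a proper morphism to a normal connected affinoid space over $K$, and $\cF$ a meromorphic sheaf on $X$.
Suppose that $\cL=\bigoplus_qR^qf_*\cF$ is lisse of rank $n$ outside a nowhere dense closed analytic subset $D$.
Then the covering $V=\Isom(\Lambda^n,\cL)$ of $Y\setminus D$ extends to a finite normal covering of $Y$.
\end{Lem}
\begin{proof}
Let $\gamma\colon C\to Y_L$ be a curve with $\gamma^{-1}(D)$ finite, and put $C^\circ=C\setminus\gamma^{-1}(D)$.
For $m\geq0$, let $f_m\colon X_m\to C$ be the $m$-fold fiber power of $X_L\times_{Y_L}C$ over $C$,
and $\cF_m$ the $m$-th external tensor power of the pullback of $\cF$.
The space $X_m$ is quasi-compact and separated, and $\cF_m$ is meromorphic.
By Theorem \ref{finiteness} (ii), applied to a finite affinoid covering of $X_m$ and its intersections,
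the groups $H^q(f_m^{-1}(C^\circ),\cF_m)$ are finite.

By proper base change and the K\"unneth formula,
$\bigoplus_qR^qf_{m*}\cF_m$ is isomorphic to $(\gamma^*\cL)^{\otimes m}$, which is lisse on $C^\circ$.
By Lemma \ref{tensor} (i), the Leray spectral sequence over $C^\circ$ degenerates.
Hence $H^1(C^\circ,(\gamma^*\cL)^{\otimes m})$ is finite for every $m$.
By Lemma \ref{tensor} (ii), $H^1(V_\gamma,\Lambda)$ is finite, and Theorem \ref{extension} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $Y$ is a reduced affinoid, and we use induction on $d=\dim Y$.
Put $\cL=\bigoplus_qR^qf_*\cF$.
This is a finite sum and its formation commutes with base change.
By Corollary \ref{serre}, it is enough to show that $\cL$ is algebraic.

Let $Y'\to Y$ be a morphism from a reduced affinoid of dimension at most $d$.
We claim that $\cL|_{Y'}$ is algebraic if it is lisse on a dense Zariski open subset $U$.
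We may assume $U$ is normal.
On $Y'\setminus U$, the sheaf $\cL$ is algebraic by the induction hypothesis and Theorem \ref{criterion},
so it satisfies $(*)$ there.
For the connected components of $U$, the finite morphisms required in $(*)$ are given by Lemma \ref{monodromy},
applied to the components of the normalization of $Y'$.
The claim follows from Lemma \ref{algebraic}.

Next, suppose that $\cL$ is algebraic on the members of an elementary covering of such a $Y'$,
and let $g\colon Y''\to Y'$ be the corresponding blow-up.
Then $\cL|_{Y''}$ is meromorphic.
By Lemma \ref{faithful} (ii), it is lisse outside a nowhere dense closed analytic subset $D''$.
As $g$ is projective, $g(D'')$ is a closed analytic subset of $Y'$.
Its union with the center of the blow-up is nowhere dense, and $\cL|_{Y'}$ is lisse outside this union.
By the claim, $\cL|_{Y'}$ is algebraic.

By Corollary \ref{generically lisse} and the claim, $\cL$ is algebraic on the members of a blow-up covering of $Y$.
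Descending along the finitely many elementary coverings from which it is built, we find that $\cL$ is algebraic on $Y$.
\end{proof}

\begin{Cor}
Let $f\colon X\to Y$ be a proper morphism of rigid spaces over $K$, with $Y$ quasi-compact.
There is a finite partition of $Y$ into Zariski locally closed subsets
on each of which the $\mathbb{F}_\ell$-Betti numbers of the geometric fibers of $f$ are constant.
\end{Cor}
\begin{proof}
Apply Theorem \ref{main} to the constant sheaf and use proper base change.
\end{proof}

Finally we answer the second part of Question \ref{question}.
Let $D_m(X)$ be the category of locally bounded complexes on $X$ whose cohomology sheaves are meromorphic.
It is triangulated by Corollary \ref{serre}.

\begin{Cor}\label{six}
Consider separated rigid spaces over $K$.
\begin{enumerate}[{\rm (i)}]
\item Let $\bar f\colon\overline X\to Y$ be proper, $j\colon X\to\overline X$ a Zariski open immersion, and $f=\bar f\circ j$.
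For $\cF\in D_m(\overline X)$, the complexes $Rf_!j^*\cF$ and $Rf_*j^*\cF$ belong to $D_m(Y)$.
\item The categories $D_m$ are stable under $\otimes$ and $\RHom$, and under $f^*$ and $Rf^!$ for every morphism $f$.
\end{enumerate}
\end{Cor}
\begin{proof}
(i) The complex $j_!j^*\cF$ belongs to $D_m(\overline X)$.
So does $Rj_*j^*\cF$, by Theorem \ref{finiteness} (i).
Now apply Theorem \ref{main} to $\bar f$.

(ii) The cases of $\otimes$ and $f^*$ are clear, and the other two are local.
Locally, $f$ is a closed immersion $i$ followed by a smooth morphism.
For a smooth morphism, $Rf^!$ is a shift and twist of $f^*$.
For $i$, with open complement $j$, we use the triangle $i_*Ri^!\cG\to\cG\to Rj_*j^*\cG$.
For $\RHom(\cF,\cG)$ on an affinoid, we may assume $\cF=i_*j_!\cL$,
where $i$ is a closed immersion, $j$ is a Zariski open immersion,
and $\cL$ is the analytification of a lisse sheaf.
Then
$$\RHom(\cF,\cG)\simeq i_*Rj_*j^*(j_!\cL^\vee\otimes Ri^!\cG),$$
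which belongs to $D_m$ by the cases already treated.
\end{proof}

\end{document}
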